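\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\ess}{\mathbf{S}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\ul}{\underline}
\newcommand{\sm}{\wedge}
\newcommand{\ad}{\mathrm{ad}}
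\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[The Segal conjecture for compact Lie groups]{Stable maps between classifying spaces and \\ the Segal conjecture for compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the $p$-complete homotopy type of the spectrum of stable maps from $BG$ to $BL$, for all compact Lie groups $G$ and $L$ and all primes $p$. Taking $L$ trivial gives the stable cohomotopy of $BG$ in every degree, and extends the theorem of Carlsson, Douglas, and Dundas from tori to arbitrary compact Lie groups.

For odd $p$ the answer is the $p$-toral part of the tom Dieck splitting, with the wedge replaced by a product. We show that this formula is false in general for $p=2$, and that it is corrected by admitting non-closed subgroups defined over $\bQ(\sqrt{-7})$.
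\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}

For a finite group $G$, the stable cohomotopy of $BG$ can be read off from the subgroups of $G$. Carlsson's proof of the Segal conjecture~\cite{carlsson} identifies the dual of $BG_+$ with a completion of the fixed points of the equivariant sphere, and tom Dieck's splitting breaks those fixed points into classifying spaces of Weyl groups. Lewis, May, and McClure~\cite{lmm} and May, Snaith, and Zelewski~\cite{msz} extended the description to stable maps from $BG$ to $BL$, for any compact Lie group $L$.

When $G$ is a compact Lie group, there is still a splitting and a comparison map
$$\bigvee_{(H)} BW_G(H)^{\ad} \simeq \ess^G \longrightarrow F(BG_+,\ess).$$
Here $W_G(H)=N_G(H)/H$, and the superscript denotes the Thom spectrum of the adjoint representation. The target is harder to understand. The circle was treated by Nishida~\cite{nishida} and Ravenel~\cite{ravenel}. Feshbach~\cite{feshbach} proved that the comparison map has dense image on $\pi_0$, under a hypothesis that excludes certain quaternionic actions on the maximal torus, and Bauer~\cite{bauer} showed that density can fail in general. Minami~\cite{minami} extended the density theorem to homotopy classes of stable maps $BG_+\to BL_+$. Lee~\cite{lee} used the comparison map to obtain $p$-adic splitting results for the dual of $BG_+$.

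Carlsson, Douglas, and Dundas~\cite{cdd} computed all the $p$-adic cohomotopy groups of the classifying space of a torus, and proposed the general compact Lie group as the next case. To our knowledge that case has remained open. The recent generalizations of the Segal conjecture by Bergsaker and Rognes~\cite{br} and Nikolaus~\cite{nikolaus} enlarge the class of coefficients, and concern finite groups.

The calculation in~\cite{cdd} filters the fixed points of the sphere by rank, and uses the fact that an orbit of an abelian group restricts to orbits of a single type. This fails for nonabelian groups. We do not construct a filtration. Instead we show that the tom Dieck summands are independent, that they span a dense subobject, and that they are built from a finite supply of spectra. These three facts determine the homotopy type.

\subsection{Results and future directions}

Fix a prime $p$ and compact Lie groups $G$ and $L$. A compact Lie group is \emph{$p$-toral} if it is an extension of a finite $p$-group by a torus. For a closed subgroup $P\le G$ and a continuous homomorphism $\rho\colon P\to L$, let $W(P,\rho)$ be the Weyl group of the graph of $\rho$ in $G\times L$. It acts on the Lie algebra $\ad\, W_G(P)$. Let $B_GL$ be the classifying $G$-space for principal $L$-bundles.

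Let $\TT$ be a maximal torus of $G$. Call $G$ \emph{$p$-rational} if, for every $p$-subgroup $\pi$ of $N_G(\TT)/\TT$, the simple summands of the $\bQ[\pi]$-module $\pi_1(\TT)\otimes\bQ$ remain simple over $\bQ_p$. This always holds for odd $p$. For $p=2$ it holds whenever $N_G(\TT)/\TT$ has no generalized quaternion subquotient of order at least $16$; see Lemma~\ref{lem-approx}.

\begin{theorem}\label{thm-closed}
Suppose that $p$ is odd, or more generally that $G$ is $p$-rational. There is an equivalence
$$F(BG_+,\Sigma^\infty BL_+)_p\ \simeq\ \prod_{(P,\rho)} \big(BW(P,\rho)^{\ad\, W_G(P)}\big)_p .$$
The product is over the conjugacy classes of pairs consisting of a closed $p$-toral subgroup $P\le G$ and a continuous homomorphism $\rho\colon P\to L$. In particular
$$F(BG_+,\ess_p)\ \simeq\ \prod_{(P)} \big(BW_G(P)^{\ad}\big)_p .$$
Moreover the comparison map $\pi^G_*(\Sigma^\infty B_GL_+)\to\pi_*F(BG_+,\Sigma^\infty BL_+)_p$ has dense image in every degree.
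\end{theorem}

Density refers to the profinite topology given by the skeleta of $BG$ and the powers of $p$.

\begin{example}
For the $n$-torus we obtain the spectrum underlying the computation of~\cite{cdd}:
$$F(B\TT^n_+,\ess_p)\simeq \ess_p\times\prod_{r=1}^n\prod_{\bN}(\Sigma^\infty S^r\sm B\TT^r_+)_p .$$
The closed $2$-toral subgroups of $SU(2)$ are the cyclic and quaternion $2$-groups, the circle, and its normalizer. With $2$-completion and suspension spectra understood,
$$F(BSU(2)_+,\ess)\simeq \ess\times BSU(2)^{\ad}\times BSO(3)^{\ad}\times B\Sigma_{3+}\times\prod_{\bN}\big(BO(2)^{\ad}\times BC_{2+}\big).$$
\end{example}

To remove the hypothesis we must allow subgroups that are not closed. A \emph{$p$-torus} is a group isomorphic to $(\bZ/p^\infty)^r$. A \emph{discrete $p$-toral group} $P$ is an extension of a finite $p$-group by a $p$-torus $P_0$. A $p$-torus $A$ in a compact Lie group has as closure a torus $\bar A$, and it determines a subspace $\cV(A)\subseteq\pi_1(\bar A)\otimes\bQ_p$. For a subfield $k\subseteq\bQ_p$, we say $A$ is \emph{defined over $k$} if $\cV(A)$ is spanned by vectors of $\pi_1(\bar A)\otimes k$.

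In section~\ref{sec-torus} we attach to each discrete $p$-toral subgroup $P\le G\times L$ with $P\cap L=1$ a Weyl group $W(P)$ and a spectrum $X(P)$. The group $W(P)$ is a union of compact open subgroups $W_m$, and $X(P)$ is the homotopy limit along transfers of the Thom spectra of $\Lie(W(P)/C_L(P))$ over the $BW_m$. It is itself the Thom spectrum of a $p$-adic spherical fibration over $BW(P)$.

\begin{theorem}\label{thm-general}
Let $G$, $L$, and $p$ be arbitrary. Put $k=\bQ$ if $p$ is odd, and $k=\bQ(\sqrt{-7})\subset\bQ_2$ if $p=2$. There is an equivalence
$$F(BG_+,\Sigma^\infty BL_+)_p\ \simeq\ \prod_{(P)}X(P),$$
where the product is over the conjugacy classes of discrete $p$-toral subgroups $P\le G\times L$ such that $P\cap L=1$ and $P_0$ is defined over $k$.
\end{theorem}

The extra subgroups change the homotopy type itself, and not only the image of the comparison map.

\begin{theorem}\label{thm-counter}
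There is a semidirect product $G=\TT^8\rtimes Q_{16}$ for which $F(BG_+,\ess_2)$ is not homotopy equivalent to the product of the spectra $(BW_G(P)^{\ad})_2$ over the conjugacy classes of closed $2$-toral subgroups.
\end{theorem}

Section~\ref{sec-profinite} gives a criterion for a spectrum to be a product, and section~\ref{sec-fixed} sets up the equivariant theory. The approximation by finite $p$-subgroups used there goes back to Feshbach. Section~\ref{sec-weyl} constructs the factors and proves their independence; for closed subgroups and trivial $L$ this overlaps with the subject of~\cite{lee}. Section~\ref{sec-density} proves density and finiteness and deduces Theorems~\ref{thm-closed} and~\ref{thm-general}. The role of rational representations of $p$-groups in density questions is already present in~\cite{feshbach,bauer,minami}. Section~\ref{sec-two} proves Theorem~\ref{thm-counter}.

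As in the case of the torus, the product decompositions depend on choices, and we do not describe the composition pairing in terms of them. That problem, and the analogue of Theorem~\ref{thm-general} for $p$-compact groups, are natural next steps.

\section{Profinite spectra}\label{sec-profinite}

From now on nonequivariant spectra are implicitly $p$-completed, except that $E$ always denotes a finite spectrum. We write $hM$ for the functor $E\mapsto[E,M]$. Statements about elements or subgroups of $hM$ are meant for each $E$.

\subsection{Topologies on homotopy groups}

\begin{definition}
A spectrum is of \emph{finite type} if it is connective and its homotopy groups are finitely generated $\bZ_p$-modules. A spectrum $M$ is \emph{profinite} if the groups $[E,M]$ are given second countable pro-$p$ topologies, naturally in $E$. A map of profinite spectra is \emph{continuous} if it is continuous on these groups.
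\end{definition}

A spectrum of finite type is profinite, and every map from it to a profinite spectrum is continuous. For a tower of profinite spectra and continuous maps, $\lim^1$ vanishes by compactness, so $h(\holim M_m)=\lim hM_m$. The next lemma is a standard fact about phantom maps; compare~\cite{cs}.

\begin{lemma}\label{lem-phantom}
If $M$ is profinite, then for every $X$ the maps $X\to M$ correspond bijectively to the natural transformations $hX\to hM$. Consequently, a map $M\to M'$ that is injective on $h$ is split injective.
\end{lemma}

\begin{proof}
The group of natural transformations is $\lim_E[E,M]$, taken over the finite subcomplexes of $X$. Filtered limits of compact groups are exact, so this is a cohomology theory in $X$. It agrees with $[X,M]$ on spheres, and hence in general. For the last statement, the map from the fiber of $M\to M'$ to $M$ vanishes on $h$, so it is null.
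\end{proof}

\subsection{A criterion for product decompositions}

Fix $Z$ of finite type. Put $R=[Z,Z]$, with Jacobson radical $\fr$. Let $M$ be profinite. The subgroups $\{f: f_*[E,Z]\subseteq O\}$, for $O\subseteq[E,M]$ open, define a topology on $[Z,M]$. By Lemma~\ref{lem-phantom}, this makes $[Z,M]$ a second countable profinite right module over the profinite ring $R$. For $\cN\subseteq[Z,M]$, let $\cN\cdot hZ\subseteq hM$ be the sum of the images of the maps in $\cN$. We say that $Z$ \emph{generates} $M$ if $[Z,M]\cdot hZ$ is dense in $hM$.

We recall the theory of projective covers of profinite modules~\cite{gabriel,brumer}. Each finite simple module $\sigma$ has a projective cover $e_\sigma R$, with $e_\sigma$ idempotent. The \emph{top} of a profinite module is its quotient by the intersection of the maximal open submodules. It has the form $\prod_\sigma\sigma^{m_\sigma}$. The module then has a projective cover $\prod_\sigma(e_\sigma R)^{m_\sigma}$, whose kernel lies in $\prod_\sigma(e_\sigma\fr)^{m_\sigma}$. In the second countable case there are countably many factors.

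\begin{lemma}\label{lem-cover}
Let $M$ be profinite, and let $\cN\subseteq[Z,M]$ be a closed submodule with $\cN\cdot hZ$ dense in $hM$. Then $\cN=[Z,M]$, this module is projective, and
$$M\simeq\prod_\sigma(e_\sigma Z)^{m_\sigma},$$
where $m_\sigma$ is the multiplicity of $\sigma$ in its top. Moreover $hM=[Z,M]\cdot hZ$.
\end{lemma}

\begin{proof}
Choose a projective cover $\prod_je_jR\to\cN$, and put $Y=\prod_je_jZ$. The images $f_j\in\cN$ of the $e_j$ tend to zero. Hence $\sum f_j$ converges to a continuous transformation $hY\to hM$, which is realized by a map $f\colon Y\to M$. Its image on $h$ is closed and dense, so it is surjective on $h$. The fiber $Y'$ of $f$ is therefore profinite, and it splits off $Y$ by Lemma~\ref{lem-phantom}. It follows that $[Z,Y]\to[Z,M]$ is onto, so $\cN=[Z,M]$. It also follows that $[Z,Y']\subseteq\prod_je_j\fr$.

We claim that $Y'\simeq *$. Let $\epsilon$ be an idempotent of $Y$ with image $Y'$. Let $I=H_n(Z;\FF_p)$, a finite left $R$-module. As the factors of $Y$ are connective, $H_n(Y;\FF_p)=\prod_je_jI$. For a submodule $I'\subseteq I$ we have
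$$\prod\nolimits_je_jI'=[Z,Y]\cdot I'.$$
Indeed, $(x_j)=\sum_{v\in I'}\delta_v(v)$, where $\delta_v\colon Z\to Y$ has $j$-th component $e_j$ if $x_j=v$, and $0$ otherwise. So if $H_n(Y';\FF_p)\subseteq\prod e_jI'$, then applying $\epsilon$ gives
$$H_n(Y';\FF_p)\subseteq[Z,Y']\cdot I'\subseteq\prod\nolimits_je_j\fr I'.$$
Since $\fr$ acts nilpotently on $I$, we get $H_n(Y';\FF_p)=0$ for all $n$. The spectrum $Y'$ is connective and $p$-complete, so it is contractible.

Finally, let $z_1,\dots,z_s$ generate $[E,Z]$ over $\bZ_p$. Any element of $[E,Y]=\prod e_j[E,Z]$ can be written as $\sum_t\delta_tz_t$ with $\delta_t\in\prod_j\bZ_pe_j\subseteq[Z,Y]$.
\end{proof}

\begin{prop}\label{prop-criterion}
Let $M$ be profinite, and let $X_i\to M$ be countably many maps from spectra of finite type. Suppose that
\begin{enumerate}
\item[1.] the map $\bigoplus_ihX_i\to hM$ is injective,
\item[2.] its image is dense, and
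\item[3.] some spectrum $Z$ of finite type generates $M$.
\end{enumerate}
Then $M\simeq\prod_iX_i$.
\end{prop}

\begin{proof}
Let $X$ be a finite wedge of distinct $X_i$. By Lemma~\ref{lem-phantom}, $X\to M$ splits. The equation $hM=[Z,M]\cdot hZ$ passes to retracts, so Lemma~\ref{lem-cover} applies to $X$. It also applies to the cofiber $M/X$, with the quotient topology. Thus $[Z,M/X]$ is projective, and $[Z,X]\to[Z,M]$ splits continuously. We conclude that the direct sum of the tops of the $[Z,X_i]$ injects into the top of $[Z,M]$.

Let $\cN$ be the closure of $\sum_i[Z,X_i]$ in $[Z,M]$. Then $\cN\cdot hZ$ contains every $hX_i$, so $\cN=[Z,M]$ by Lemma~\ref{lem-cover}. The direct sum of the tops is therefore dense in the top of $[Z,M]$. Passing to isotypic components, we find
$$m_\sigma(M)=\sum_im_\sigma(X_i)\quad\text{in }\{0,1,2,\dots,\aleph_0\}.$$
Now apply the product formula of Lemma~\ref{lem-cover} to $M$ and to each $X_i$.
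\end{proof}

\section{Completed fixed points}\label{sec-fixed}

We express the spectrum of stable maps in terms of equivariant fixed points. The formalism has to survive passage to subgroups and quotients of $G\times L$, so we begin by recording the position of $L$ in such groups. We use~\cite{lms} for equivariant stable homotopy theory.

\subsection{Marked groups and families}

A \emph{marked group} is a Lie group $U$ with a chosen compact normal subgroup $L_U$. We put $\ul U=U/L_U$, and write $\ul H$ for the image in $\ul U$ of a subgroup $H$. We call $H$ a \emph{graph} if $H\cap L_U=1$. A closed subgroup $V$ is marked by $V\cap L_U$, and the quotient by a closed normal graph is marked by the image of $L_U$. The basic example is $\Pi=G\times L$, marked by $L$.

A \emph{family} $\cF$ in $U$ is a set of finite $p$-subgroups, all of them graphs, that is closed under conjugation and passage to subgroups. Suppose $U$ is compact. Let $E\cF$ be the universal $U$-space of the family, and let $B\cF$ be the $\ul U$-space $E\cF/L_U$. For any $L_U$-free $U$-complex $Y$ and any finite $Q\le\ul U$,
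\begin{equation}\label{eq-fixed}
(Y/L_U)^Q=\coprod\nolimits_HY^H/C_{L_U}(H),
\end{equation}
where $H$ runs over the finitely many $L_U$-conjugacy classes of graphs with $\ul H=Q$.

For a compact Lie group $J$ and a based $J$-complex $Y$, the tom Dieck splitting~\cite[V.11]{lms} is a natural equivalence
$$(\Sigma^\infty Y)^J\simeq\bigvee\nolimits_{(Q)}(S^{\ad\, W_J(Q)}\sm Y^Q)_{hW_J(Q)},$$
indexed by the conjugacy classes of closed subgroups. Together with \eqref{eq-fixed}, it gives
\begin{equation}\label{eq-td}
(\Sigma^\infty B\cF_+)^{\ul U}\simeq\bigvee_{(H)\subseteq\cF}BW_U(H)^{\fa(H)},\qquad\fa(H)=\Lie(\ul U)^H.
\end{equation}

Let $\cP$ be the family of all finite $p$-subgroups of $J$. Define
$$\widehat Y^J=F\big(E\cP_+,(\Sigma^\infty Y)_p\big)^J,\qquad M(U;\cF)=\widehat{(B\cF_+)}{}^{\ul U}.$$
We write $M(U)$ when $\cF$ is the largest family. For all the spaces $Y$ we use, the spectra $(\Sigma^\infty Y)^Q$ with $Q\in\cP$ are of finite type. Then $[E,\widehat Y^J]$ is a limit of finitely generated $\bZ_p$-modules, indexed by the finite subcomplexes of a countable model of $E\cP$. Thus $\widehat Y^J$ is profinite.

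\begin{prop}\label{prop-segal}
The comparison map $M(\Pi)\to F(BG_+,\Sigma^\infty BL_+)_p$ is a continuous equivalence.
\end{prop}

\begin{proof}
For the largest family $\cF$, the map $B\cF\to B_GL$ is an equivalence on the fixed points of finite $p$-groups, by \eqref{eq-fixed}. The Segal conjecture in the form of~\cite{carlsson,lmm,msz} says that, for a finite $p$-group $Q$, the map $(\Sigma^\infty B_QL_+)^Q\to F(BQ_+,\Sigma^\infty BL_+)$ is a $p$-adic equivalence. Hence $(\Sigma^\infty B_GL_+)_p$ and its Borel completion agree after applying $F(E\cP_+,-)$. Finally $E\cP\times EG\simeq EG$.
\end{proof}

\subsection{Restriction, inflation, and induction}

Let $f\colon V\to U$ be a homomorphism of compact marked groups that carries $L_V$ isomorphically to $L_U$. Let $f^*\cF$ consist of the finite $p$-subgroups of $V$ with image in $\cF$. The map $B(f^*\cF)\to B\cF$ is an equivalence on the fixed points of finite $p$-groups, so we obtain
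$$f^*\colon M(U;\cF)\to M(V;f^*\cF).$$
We call this \emph{restriction} when $f$ is an inclusion and \emph{inflation} when $f$ is a quotient map. We usually write $\cF$ for $f^*\cF$.

For a closed subgroup $V\le U$ and a family $\cF'\subseteq\cF$ in $V$, \emph{induction}
$$\ind_V^U\colon M(V;\cF')\to M(U;\cF)$$
is induced by $B\cF'\to B\cF$, followed by the transfer along the stable map $S^0\to(\ul U/\ul V)_+$. All of these operations are continuous. The usual properties of the transfer~\cite[IV]{lms} give the following.
\begin{enumerate}
\item[1.] Induction is transitive. It commutes with inflation along a closed normal graph of $U$ that is contained in $V$.
\item[2.] If $V$ is open in $U$, and $U'\supseteq L_U$ is a closed subgroup with $VU'=U$, then
\begin{equation}\label{eq-coset}
\res^U_{U'}\ind_V^U=\ind_{V\cap U'}^{U'}\res^V_{V\cap U'}.
\end{equation}
\item[3.] If $\ul U$ is finite, the summand of $H$ in \eqref{eq-td} is $M(W_U(H);\{1\})$. It is included by inflation to $N_U(H)$ followed by induction to $U$.
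\end{enumerate}

\subsection{Discretization}

Let $U$ be compact. The quotient of $\ul U$ by the commutator subgroup of its identity component is an extension of a finite group by a torus $C$. Choose a finite subgroup $\Delta$ of this quotient that meets every component, taking it to be a $p$-group if $\ul U$ is $p$-toral. Let $U_m\le U$ be the preimage of $\Delta\cdot C[p^m]$. The \emph{discretization} of $U$ is $\breve U=\bigcup U_m$, topologized so that the $U_m$ are open. The coset spaces $U/U_m$ are tori, and for large $m$ the maps $U/U_m\to U/U_{m+1}$ vanish on reduced mod $p$ homology.

\begin{lemma}\label{lem-basic}
Let $U$ be a compact marked group and $\cF$ a family.
\begin{enumerate}
\item[1.] If $L_U\le U_0\le U_1\le\cdots$ are closed subgroups and the telescope of the $U/U_m$ is $\FF_p$-acyclic, then $M(U;\cF)\simeq\holim_mM(U_m;\cF)$.
\item[2.] If $L_U\le U'\le U$ and $\chi(U/U')$ is prime to $p$, then $\ind_{U'}^U\res^U_{U'}$ is an automorphism of $M(U;\cF)$.
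\item[3.] For $\cF'\subseteq\cF$, the map $hM(U;\cF')\to hM(U;\cF)$ is injective.
\item[4.] If $\cF$ has finitely many conjugacy classes, then $(\Sigma^\infty B\cF_+)^{\ul U}\to M(U;\cF)$ is a $p$-adic equivalence.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The telescope $D$ is finite-dimensional. By Smith theory, $D^Q$ is $\FF_p$-acyclic for all $Q\in\cP$. Thus $\Sigma^\infty(D\times E\cP)_+\to\Sigma^\infty E\cP_+$ is a mod $p$ equivalence of $\ul U$-spectra. Map it into $(\Sigma^\infty B\cF_+)_p$.

(2) The composite is multiplication by the equivariant Euler characteristic of $U/U'$. For $Q\in\cP$, this restricts to a unit in the $p$-completed Burnside ring of $Q$, which is a local ring.

(3) The arguments for (1) and (2) apply to any $\widehat Y^{\ul U}$. A maximal $p$-toral subgroup of $\ul U$ has coset space of Euler characteristic prime to $p$, and its discretization is a union of finite $p$-groups. Hence
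\begin{equation}\label{eq-detect}
h\widehat Y^{\ul U}\longrightarrow\prod\nolimits_{Q\in\cP}h(\Sigma^\infty Y)^Q
\end{equation}
is injective. For each $Q$, the map $(\Sigma^\infty B\cF'_+)^Q\to(\Sigma^\infty B\cF_+)^Q$ is the inclusion of a wedge summand, by \eqref{eq-td}.

(4) Let $\widetilde E\cP$ be the cofiber of $E\cP_+\to S^0$. For $Q\in\cP$, the smash product of $\widetilde E\cP$ with the dual of $(\ul U/Q)_+$ is trivial. Therefore $(\Sigma^\infty Y)^{\ul U}_p\simeq\widehat Y^{\ul U}$ when $Y$ is a finite complex with cells of type $\ul U/Q$. Now $E\cF$ is the union of the iterated joins of a finite union of orbits. So $B\cF$ is a union of such finite complexes, whose inclusions are more and more highly connected on all fixed point sets. Both functors of $Y$ preserve connectivity, by the tom Dieck splitting and by \eqref{eq-detect}.
\end{proof}

\begin{definition}
A marked group $\Gamma$ is \emph{tame} if it is the union of an increasing sequence of compact open subgroups $\Gamma_m\supseteq L_\Gamma$, and it contains a $p$-torus $\Theta$ as a discrete, normal, cocompact subgroup. We then put $M(\Gamma;\cF)=\holim_mM(\Gamma_m;\cF)$.
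\end{definition}

Restriction and inflation extend to tame groups, as does Lemma~\ref{lem-basic}.3. By Lemma~\ref{lem-basic}.1, $M(U;\cF)\simeq M(\breve U;\cF)$ for compact $U$. A quotient of a tame group by a finite normal graph is tame.

\begin{lemma}\label{lem-tame}
If $U$ is compact and $A$ is a normal $p$-torus in $U$ that is a graph, then $A$ is discrete in $\breve U$ and $\breve U/A$ is tame. A tame group has finitely many conjugacy classes of subgroups of each finite order, and the Weyl group of a finite subgroup is tame.
\end{lemma}

\begin{proof}
The group $A$ lies in the identity component $D$ of the center of $U^\circ$. In $\pi_1(D)\otimes\bQ_p$, choose a $\pi_0U$-invariant complement to $\pi_1(D\cap L_U)\otimes\bQ_p$ that contains $\cV(A)$. The corresponding $p$-torus $\Theta\supseteq A$ maps onto $C[p^\infty]$ with finite kernel. So it is discrete, normal, and cocompact in $\breve U$, and $\Theta/A$ has these properties in $\breve U/A$.

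Let $\Gamma$ be tame and $H$ finite. There are finitely many conjugacy classes of homomorphisms from $H$ to the compact group $\Gamma/\Theta$. The lifts of each are classified up to $\Theta$-conjugacy by the finite group $H^1(H;\Theta)$. If $H\le\Gamma$, then $C_\Gamma(H)\to C_{\Gamma/\Theta}(H)$ has kernel $\Theta^H$ and open image. Hence the maximal divisible subgroup of $\Theta^H$ is discrete, normal, and cocompact in $N_\Gamma(H)$.
\end{proof}

\section{Thom spectra of Weyl groups}\label{sec-weyl}

We now construct the factors of the product decompositions, map them to $M(\Pi)$, and show that they are independent.

\subsection{Limits of transfers}

The first lemma is a fiberwise version of the identification of $\holim_m\Sigma^\infty B\TT^r[p^m]_+$ with $\Sigma^\infty S^r\sm B\TT^r_+$ that is used in~\cite{cdd}.

\begin{lemma}\label{lem-thom}
Let $W=\bigcup W_m$ be tame, with $\Theta$ of rank $r$, and let $\xi$ be a real representation of $W/\Theta$. There is a stable $p$-adic spherical fibration $S^\Theta$ of dimension $r$ over $BW$ such that the homotopy limit along transfers satisfies
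$$\holim_mBW_m^\xi\simeq BW^{\xi+S^\Theta}.$$
This spectrum is of finite type.
\end{lemma}

\begin{proof}
By cofinality we may assume that $W_m\Theta=W$ and $W_m\cap\Theta=\Theta[p^m]$. Let $B$ be the fiberwise $p$-completion of $BW\to B(W/\Theta)$. Its fiber is $K(\Lambda,2)$ with $\Lambda\cong\bZ_p^r$, and $BW\to B$ has $\FF_p$-acyclic fibers. The homotopy fiber of $BW_m\to B$ is $\Xi_m=K(p^{-m}\Lambda,1)$.

The transfer $H_i(\Xi_{m+1};\FF_p)\to H_i(\Xi_m;\FF_p)$ is an isomorphism for $i=r$ and zero otherwise. So the fiberwise limit $S^\Theta$ of the spectra $\Sigma^\infty\Xi_{m+}$ is a $p$-adic $r$-sphere. In the tower of cofibers of the maps $S^\Theta\to\Sigma^\infty\Xi_{m+}$, the transition maps vanish on mod $p$ homology. By the Serre spectral sequence, $B^{\xi+S^\Theta}\to\{BW_m^\xi\}$ is a pro-isomorphism on each mod $p$ homology group. All these spectra are connective and have finite mod $p$ homology in each degree, so the map to the homotopy limit is an equivalence.
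\end{proof}

Let $H$ be a finite $p$-subgroup of a tame group $\Gamma$, and suppose $H$ is a graph. Put $W=W_\Gamma(H)$ and $\fa=\Lie(\ul\Gamma)^H$, and define
$$X(\Gamma,H)=\holim_mBW_m^{\fa}.$$
Lemma~\ref{lem-thom} applies, since a discrete normal subgroup of $\Gamma$ centralizes $\Gamma^\circ$.

\begin{prop}\label{prop-split}
Let $\cF'\subseteq\cF$ be families in a tame group $\Gamma$, each with finitely many conjugacy classes. Then $M(\Gamma;\cF')\to M(\Gamma;\cF)$ is the inclusion of a wedge summand, with complement the wedge of the $X(\Gamma,H)$ over the classes $(H)$ in $\cF\setminus\cF'$. In particular $M(\Gamma;\cF)$ is of finite type.
\end{prop}

\begin{proof}
The map splits by Lemmas~\ref{lem-basic}.3 and~\ref{lem-phantom}. It suffices to identify the cofiber when $\cF\setminus\cF'$ is a single class $(H)$. By Lemma~\ref{lem-basic}.4 and \eqref{eq-td}, the cofiber for $\Gamma_m$ is the wedge of the $BW_{\Gamma_m}(H')^{\fa(H')}$, over the $\Gamma_m$-classes of $\Gamma$-conjugates $H'$ of $H$. This is the Thom spectrum of $\fa$ over
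$$Y_m=EW\times_W(\Gamma/\Gamma_m)^H.$$

The restriction from $\Gamma_{m+1}$ to $\Gamma_m$ is the transfer for the finite covering $Y_m\to Y_{m+1}$. To see this, recall that a $J$-spectrum $Y$ concentrated at one conjugacy class $(Q)$ has fixed points $(S^{\ad\, W_J(Q)}\sm\Phi^QY)_{hW_J(Q)}$, naturally in $Y$. Restriction to an open subgroup $J'$ is induced by the transfer $S^0\to(J/J')_+$, and $\Phi^Q$ of this map is the transfer $S^0\to(J/J')^Q_+$. We apply this to $B\cF/B\cF'$, which is concentrated at finitely many classes of the same order.

The base coset gives a component $BW_m$ of $Y_m$, where $W_m=N_{\Gamma_m}(H)/H$. The space $Y_m$ has finitely many components, and any finite subset of $\Gamma/\Gamma_m$ maps to the base coset of $\Gamma/\Gamma_n$ for large $n$. So $Y_m\to Y_n$ factors through $BW_n$ for large $n$. The projections $Y_m^{\fa}\to BW_m^{\fa}$ therefore form a pro-isomorphism.
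\end{proof}

\subsection{The spectra associated to a $p$-torus}\label{sec-torus}

Let $A\le\Pi$ be a $p$-torus that is a graph. Write $A_l=A[p^l]$ and $N=N_\Pi(A)$. The closed subgroups $N_\Pi(A_l)$ decrease with $l$ and have intersection $N$. Hence $N$ is closed, and $N=N_\Pi(A_l)$ for large $l$.

\begin{lemma}\label{lem-classes}
Every discrete $p$-toral subgroup $P\le\Pi$ with $P_0=A$ is $N$-conjugate to a subgroup of $\breve N$. Two such subgroups of $\breve N$ that are conjugate in $\Pi$ are conjugate in $\breve N$.
\end{lemma}

\begin{proof}
The coset space $N/\breve N=C/(C\cap\Delta)C[p^\infty]$ is a uniquely $p$-divisible abelian group, on which the finite $p$-group $P/A$ acts by affine maps. Averaging produces a fixed point, which proves the first claim.

If $P\le\breve N$, the action is linear and every fixed point is a norm. The connected center of $N^\circ$ maps onto $C$, and norms of its elements centralize $P$. So $C_N(P)$ acts transitively on $(N/\breve N)^P$. This gives the second claim, because an element conjugating one of the subgroups to the other must lie in $N$.
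\end{proof}

For a discrete $p$-toral graph $P\le\breve N$ with $P_0=A$, we define
$$W(P)=N_{\breve N}(P)/P,\qquad X(P)=X(\breve N/A,P/A).$$
For $c\ge0$, let $\cF_c$ be the family of finite $p$-subgroups whose image in $N/A$ is a graph of order at most $p^c$. We use this notation in $\breve N/A$ and in each $N/A_l$, including $N/A_0=N$. Put $M_c(A)=M(\breve N/A;\cF_c)$. By Proposition~\ref{prop-split} and Lemmas~\ref{lem-tame} and~\ref{lem-classes}, there are splittings, compatible as $c$ varies,
\begin{equation}\label{eq-Mc}
M_c(A)\simeq\bigvee_{(P):\ P_0=A,\ |P/A|\le p^c}X(P).
\end{equation}

\begin{lemma}\label{lem-limit}
Inflation gives $hM_c(A)\cong\lim_lhM(N/A_l;\cF_c)$. The same holds with $N$ replaced by any closed subgroup containing $A$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem-basic}.1, the right side is $\lim_l\lim_mhM(N_m/A_l;\cF_c)$. This is also the limit of the $hM(N_m/B;\cF_c)$ over all pairs $(B,m)$ with $B\le A\cap N_m$ normal in $N$. The pairs $(A\cap N_m,m)$ are cofinal, and the groups $N_m/(A\cap N_m)$ exhaust $\breve N/A$.
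\end{proof}

We write an element of $hM_c(A)$ as a compatible sequence $x=(x_l)$. Inflation and induction define a map
$$\theta_A\colon M_c(A)\to M(\Pi),\qquad\theta_A(x)=\ind_N^\Pi x_0.$$
Call $A$ \emph{integral} if it is the $p$-power torsion subgroup of a closed torus $\bar A$ that is a graph. In this case we recover the classical summands.

\begin{lemma}\label{lem-integral}
Let $A$ be integral. Compatibly in $c$, the spectrum $M_c(A)$ is the wedge of the $BW(P,\rho)^{\ad\, W_G(P)}$ over the classes of closed $p$-toral graphs with identity component $\bar A$ and at most $p^c$ components. The map $\theta_A$ is the $p$-completion of a map that factors through $(\Sigma^\infty B_GL_+)^G$.
\end{lemma}

\begin{proof}
We have $N=N_\Pi(\bar A)$. The family of $p$-subgroups of $N/\bar A$ that are graphs of order at most $p^c$ pulls back to $\cF_c$, and we give it the same name. We claim that inflation
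$$hM(N/\bar A;\cF_c)\to\lim\nolimits_lhM(N/A_l;\cF_c)$$
is an isomorphism. Let $U\le N$ be the preimage of a maximal $p$-toral subgroup of $\ul N$; it contains $\bar A$. By Lemma~\ref{lem-basic}.2, the map is a retract of the corresponding map for $U$. Since $\ul U_m$ is a finite $p$-group, $U_m\cap\bar A=U_m\cap A$. By Lemmas~\ref{lem-basic}.1 and~\ref{lem-limit}, both sides of the map for $U$ are $\lim_mhM(U_m/(U_m\cap A);\cF_c)$. This proves the claim.

Thus $M_c(A)$ is the completion of $(\Sigma^\infty B\cF_{c+})^{\ul N/\ul{\bar A}}$, by Lemma~\ref{lem-basic}.4, and \eqref{eq-td} gives the splitting. The representation in \eqref{eq-td} is $\ad\, W_G(P)$ because $\ul N$ contains $C_G(\ul{\bar A})$ and so has finite index in $N_G(\ul{\bar A})$. Inflation to $\ul N$, the map to $B_GL$, and the transfer to $G$ are all defined before completion.
\end{proof}

\subsection{Independence}

\begin{prop}\label{prop-indep}
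Let $A^1,\dots,A^s$ be pairwise nonconjugate $p$-tori in $\Pi$ that are graphs. For every $c$, the map $\sum\theta_{A^i}\colon\bigoplus_ihM_c(A^i)\to hM(\Pi)$ is injective.
\end{prop}

\begin{proof}
Suppose $\sum\theta_{A^i}(x^i)=0$. Arrange that $A=A^1$ has maximal rank; by induction it suffices to show that $x=x^1$ is zero. Let $N^i$ be the normalizer of $A^i$, let $\cF^i$ be its family $\cF_c$, and put $N=N^1$.

We first observe that, for large $l$, the group $K=A_l$ has the following property:
\begin{equation}\label{eq-isolated}
g^{-1}Kg\in\cF^i\quad\text{only if}\quad i=1\text{ and }g\in N.
\end{equation}
Indeed, taking $p^c$-th powers gives $g^{-1}A_{l-c}g\le A^i$, and maximality of the rank gives $g^{-1}A_{l-c}g=A^i_{l-c}$. The sets of elements $g$ satisfying this equation are compact and decrease with $l$. For $i\neq1$ their intersection is empty, so they are eventually empty. For $i=1$ they are eventually equal to $N$. Fix such an $l$, so that in particular $N=N_\Pi(K)$.

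Define $\Phi\colon hM(\Pi)\to hM(N/K)$ as follows. Restrict to $\ul N$, take geometric $\ul K$-fixed points, and project to the term indexed by $K$ in \eqref{eq-fixed}. This makes sense because $(E\cP)^{\ul K}$ is a model of $E\cP$ for $\ul N/\ul K$, and that term is the space $B\cF$ for the largest family in $N/K$.

The element $\theta_{A^i}(x^i)$ is the image of an element $y^i\in h\widehat{Y^i}{}^{G}$, where
$$Y^i=G_+\sm_{\ul N^i}B\cF^i_+=\big((\Pi\times_{N^i}E\cF^i)/L\big)_+.$$
For $i\ne1$, the space $\Pi\times_{N^i}E\cF^i$ has no $K$-fixed points by \eqref{eq-isolated}. Hence $\Phi\theta_{A^i}(x^i)=0$.

For $i=1$, \eqref{eq-isolated} shows that the term of $(Y^1)^{\ul K}$ indexed by $K$ lies over the base coset of $G/\ul N$. It is the whole fiber $(B\cF^1)^{\ul K}$ there, since $K$ is the only member of $\cF^1$ with image $\ul K$. Let $\tau$ be the tangent space of $G/\ul N$ at the base coset. By the construction of the transfer, the $\ul N$-equivariant collapse map $Y^1\to S^\tau\sm B\cF^1_+$ sends $y^1$ to the smash product of $x_0$ with the inclusion $S^0\to S^\tau$. Since $N\supseteq C_\Pi(K)$, we have $\tau^K=0$. So on $\ul K$-fixed points the collapse map is the projection to the term indexed by $K$.

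It follows that $\Phi\theta_A(x)$ is the image in $hM(N/K)$ of the geometric fixed points of $x_0$. But $x_0$ is inflated from $x_l$, and geometric fixed points undo inflation. Thus $x_l$ maps to zero in $hM(N/A_l)$, and $x_l=0$ by Lemma~\ref{lem-basic}.3. This holds for all large $l$, so $x=0$.
\end{proof}

\section{Density and the product decompositions}\label{sec-density}

It remains to check the second and third hypotheses of Proposition~\ref{prop-criterion}. We check both on a maximal $p$-toral subgroup $S=S_G\times S_L$ of $\Pi$. Let $T=T_G\times T_L$ be the $p$-power torsion subgroup of $S^\circ$.

\subsection{Approximation of $p$-tori}

Let $\cA$ be a conjugation-invariant set of $p$-tori in $\Pi$, all of them graphs. We call $\cA$ \emph{ample} if it has the following property. Given a $p$-torus $A\le T$ that is a graph, a subgroup $\pi\le\pi_0S$ stabilizing $A$, and an integer $n$, there is a $\pi$-equivariant automorphism $\phi$ of $T$ that fixes $T_G[p^n]\times T_L$ pointwise and has $\phi(A)\in\cA$.

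\begin{lemma}\label{lem-approx}
For the field $k$ of Theorem~\ref{thm-general}, the graphs defined over $k$ form an ample set. If $G$ is $p$-rational, the integral $p$-tori form an ample set. The group $G$ is $p$-rational if $p$ is odd, or if $p=2$ and $N_G(\TT)/\TT$ has no generalized quaternion subquotient of order at least $16$.
\end{lemma}

\begin{proof}
We use Roquette's theorem~\cite{roquette}. For a finite $p$-group $\pi$, each simple factor of $\bQ[\pi]$ is a matrix algebra over $\kappa$ or over $\HH\otimes\kappa$. Here $\kappa$ is a subfield of a $p$-power cyclotomic field, and $\HH$ is the rational Hamilton quaternion algebra. The second case occurs only if $p=2$ and $\pi$ has a generalized quaternion subquotient of order $8[\kappa:\bQ]$.

The prime $p$ is totally ramified in $\kappa$, so $\kappa\otimes\bQ_p$ is a field. Also $\HH\otimes\bQ_2$ is a division algebra. This proves the last statement. If $p=2$ and $\kappa\ne\bQ$, then $\kappa$ has even local degree at $2$. So $\HH\otimes\kappa$ is ramified only at real places, and it is split by $\kappa(\sqrt{-7})$. Thus in all cases simple $k[\pi]$-modules remain simple over $\bQ_p$.

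Now let $A$, $\pi$, and $n$ be given. When $G$ is $p$-rational and we seek an integral $p$-torus, take $k=\bQ$ in what follows. Put $\Lambda_G=\pi_1S_G$ and $\Lambda_L=\pi_1S_L$. The group $A$ is the graph of an equivariant homomorphism $\rho\colon\ul A\to T_L$. The submodule $\cV=\cV(\ul A)$ of $\Lambda_G\otimes\bQ_p$ is abstractly isomorphic to $\cV_0\otimes_k\bQ_p$ for some $k[\pi]$-module $\cV_0$. Its inclusion $i$ is therefore a limit of equivariant maps $i'$ defined over $k$. Let $q$ be an equivariant retraction of $i$. For $i'$ close to $i$, the map $1+(i'-i)q$ is an automorphism of $\Lambda_G\otimes\bZ_p$ congruent to $1$ modulo $p^n$. It carries $\cV$ to a subspace defined over $k$. We may thus assume that $\cV$ is defined over $k$.

Then $\rho$ is a limit of equivariant maps $\rho'\colon\cV\to\Lambda_L\otimes\bQ_p$ defined over $k$. If $k=\bQ$, we may take the $\rho'$ in $\Hom_\pi(\Lambda_G\cap\cV,\Lambda_L)$, whose $p$-completion contains $\rho$; their graphs are then integral. For $\rho'$ close to $\rho$, the automorphism $(x,y)\mapsto(x,y+(\rho'-\rho)qx)$ has the required properties.
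\end{proof}

\subsection{The $p$-toral case}

Let $\cK$ be the set of subgroups $K\le T$ that are graphs. For $K\in\cK$, the normalizer $V_K=N_S(K)$ is open in $S$, and we discretize it by $\breve V_K=V_K\cap\breve S$. The group $\Gamma_K=\breve V_K/K$ is tame. Let $\cE$ be the family of finite $p$-subgroups of $\Gamma_K$ that are graphs and meet $T/K$ trivially. Put $Z_K=M(\Gamma_K;\cE)$. Inflation to $\breve V_K$, followed by induction from $V_K$ to $S$, defines
$$\zeta_K\colon Z_K\to M(S).$$

\begin{lemma}\label{lem-finite}
The spectra $Z_K$ are of finite type, and they represent only finitely many homotopy types.
\end{lemma}

\begin{proof}
The members of $\cE$ embed in $\pi_0S$, so the first claim follows from Lemma~\ref{lem-tame} and Proposition~\ref{prop-split}.

The group $\Gamma_K$ is an extension of $\pi=\pi_0V_K\le\pi_0S$ by the abelian group $\Omega=(T_G\times S_L^\circ)/K$. As a $\pi$-module, $\Omega$ is determined by the extension
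$$0\to T_L\to T/K\to T/KT_L\to0.$$
The Pontryagin duals of these terms are $\bZ_p[\pi]$-lattices of bounded rank. There are finitely many such lattices up to isomorphism, by the Jordan--Zassenhaus theorem~\cite{cr}, and $\mathrm{Ext}^1$ between two of them is finite. The group $H^2(\pi;\Omega)$ is also finite. So there are finitely many possibilities for $\Gamma_K$ together with its subgroups $\Omega$ and $S_L^\circ$.

The subgroup $T/K$ is the $p$-power torsion of $\Omega$. The marking corresponds to a normal subgroup of order at most $|\pi_0S|$ in $\Gamma_K/S_L^\circ$, and there are finitely many of these by Lemma~\ref{lem-tame}. These data determine $Z_K$.
\end{proof}

\begin{prop}\label{prop-toral}
Let $\cA$ be ample. The images of the maps $\zeta_K$ with $K_0\in\cA$ span a dense subfunctor of $hM(S)$.
\end{prop}

\begin{proof}
We consider only those $m$ for which $T\cap S_m=T_G[p^m]\times T_L$. The quotient $\ul S_m$ is a finite $p$-group, so only finitely many $J\in\cK$ lie in $S_m$, and they are finite. For each of them define, as above,
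$$\zeta_{J,m}\colon Z_{J,m}=M(N_{S_m}(J)/J;\cE)\to M(S_m).$$
These maps have three properties.
\begin{enumerate}
\item[(a)] The images of the $\zeta_{J,m}$ span $hM(S_m)$. Indeed, the summand of $H$ in \eqref{eq-td} is included by inflation and induction, so it factors through $\zeta_{H\cap T,m}$.
\item[(b)] Restriction to $S_m$ carries the image of $\zeta_{J,m+1}$ into that of $\zeta_{J\cap S_m,m}$. Indeed, $V=N_{S_{m+1}}(J)$ contains $T\cap S_{m+1}$, so $VS_m=S_{m+1}$ and \eqref{eq-coset} applies. The group $V\cap S_m$ normalizes $J\cap S_m$, and induction commutes with inflation.
\item[(c)] For $K\in\cK$ put $K_{(m)}=K\cap S_m$. For large $m$ we have $N_S(K_{(m)})=V_K$. Hence $Z_K=\holim_mZ_{K_{(m)},m}$, and by \eqref{eq-coset} the map $\zeta_K$ is the limit of the $\zeta_{K_{(m)},m}$.
\end{enumerate}

Let $\chi$ be a nonzero continuous character of $[E,M(S)]=\lim_m[E,M(S_m)]$. We must find $K$ with $K_0\in\cA$ and $\chi\zeta_K\ne0$. For all large $m$, the character $\chi$ comes from compatible nonzero characters $\chi_m$ of $[E,M(S_m)]$. Consider the pairs $(J,m)$ with $\chi_m\zeta_{J,m}\ne0$. By (a) there is such a pair for each $m$, and by (b) they are closed under $(J,m+1)\mapsto(J\cap S_m,m)$. K\"onig's lemma produces $K\in\cK$ with $\chi_m\zeta_{K_{(m)},m}\neq0$ for all large $m$. The subsets of $[E,Z_{K_{(m)},m}]$ on which these characters are nonzero form a tower of nonempty compact sets. By (c), $\chi\zeta_K\ne0$.

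It remains to move $K_0$ into $\cA$. Fix $m$ so large that $\chi_m$ is defined and $N_S(K_{(m)})=V_K$. Choose a $\pi_0V_K$-equivariant automorphism $\phi$ of $T$ that fixes $T\cap S_m$ pointwise and has $\phi(K_0)\in\cA$. Put $K'=\phi(K)$. Then $K'\cap S_m=K_{(m)}$, so $K'\in\cK$ and $V_{K'}=V_K$. Since $\breve V_K=T\cdot(V_K\cap S_m)$, the map $\phi$ extends to an automorphism of $\breve V_K$ that is the identity on $V_K\cap S_m$. It induces an equivalence $Z_{K'}\simeq Z_K$ over $Z_{K_{(m)},m}$. So $\zeta_K$ and $\zeta_{K'}$ have the same image after restriction to $S_m$, and $\chi\zeta_{K'}\ne0$.
\end{proof}

\subsection{The general case}

\begin{prop}\label{prop-dense}
The spectrum $M(\Pi)$ is generated by a spectrum of finite type. If $\cA$ is ample, the images of the maps $\theta_A\colon M_c(A)\to M(\Pi)$, for $A\in\cA$ and $c\ge0$, span a dense subfunctor of $hM(\Pi)$.
\end{prop}

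\begin{proof}
Under Proposition~\ref{prop-segal}, the map $\ind_S^\Pi$ is induced by the transfer $\Sigma^\infty BG_+\to\Sigma^\infty BS_{G+}$ and by $\Sigma^\infty BS_{L+}\to\Sigma^\infty BL_+$. The Euler characteristics of $G/S_G$ and $L/S_L$ are prime to $p$. So the first map is $p$-adically split injective and the second is $p$-adically split surjective. Hence $\ind_S^\Pi$ is continuous and surjective on $h$. By Proposition~\ref{prop-toral}, the images of the $\ind_S^\Pi\zeta_K$ with $K_0\in\cA$ span a dense subfunctor. By Lemma~\ref{lem-finite}, a finite wedge of spectra $Z_K$ generates $M(\Pi)$.

We finish by showing that the image of $\ind_S^\Pi\zeta_K$ lies in that of $\theta_A$, where $A=K_0$. Put $V=V_K$, a closed subgroup of $N=N_\Pi(A)$. Choose $c$ with $p^c\ge|K/A|\,|\pi_0S|$. The family $\cE$ pulls back to a subfamily of $\cF_c$ in $\breve V/A$. So an element $z\in hZ_K$ inflates, by Lemma~\ref{lem-limit}, to a compatible sequence $z_l\in hM(V/A_l;\cF_c)$. Induce each $z_l$ to $N/A_l$. Since induction commutes with inflation, we obtain an element $x\in hM_c(A)$. By transitivity,
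$$\theta_A(x)=\ind_N^\Pi\ind_V^Nz_0=\ind_S^\Pi\zeta_K(z).$$
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm-closed} and~\ref{thm-general}]
Let $\cA$ be the set of graphs defined over $k$. It is ample by Lemma~\ref{lem-approx}, and it has countably many conjugacy classes. Choose one $A$ in each class. The splittings \eqref{eq-Mc} and the maps $\theta_A$ give a map $X(P)\to M(\Pi)$ for each class $(P)$ with $P_0\in\cA$. Propositions~\ref{prop-indep} and~\ref{prop-dense} verify the hypotheses of Proposition~\ref{prop-criterion}. Together with Proposition~\ref{prop-segal}, this proves Theorem~\ref{thm-general}.

For Theorem~\ref{thm-closed}, let $\cA$ be the set of integral $p$-tori, and use the splittings of Lemma~\ref{lem-integral} in place of \eqref{eq-Mc}. The uncompleted Thom spectra have finitely generated homotopy groups, which are dense in the homotopy groups of their completions. The last statement of the theorem therefore follows from Lemma~\ref{lem-integral} and Proposition~\ref{prop-dense}.
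\end{proof}

\section{A quaternionic example at the prime 2}\label{sec-two}

In this section $p=2$ and $L=1$. Let $Q=Q_{16}$. Its faithful simple rational representation is $\HH\otimes\bQ(\sqrt2)$, of dimension $8$. Choose an invariant lattice, let $\TT^8$ be the associated torus, and put $G=\TT^8\rtimes Q$. The unique involution of $Q$ acts on $\TT^8$ by inversion.

Over $\bQ_2$, the algebra $\HH\otimes\bQ(\sqrt2)$ becomes the algebra of $2\times2$ matrices over $\bQ_2(\sqrt2)$. So there is a $Q$-invariant $2$-torus $A\le\TT^8$ of rank $4$. Its Weyl group is $W(A)=\Theta\rtimes Q$, where $\Theta$ has rank $4$ and $Q$ acts through $SL_2(\bQ_2(\sqrt2))$. The spectrum
$$X=X(A)=BW(A)^{S^\Theta}$$
is a retract of $F(BG_+,\ess_2)$, by Proposition~\ref{prop-indep} and Lemma~\ref{lem-phantom}. We show that it is not a retract of the product over closed subgroups.

\subsection{Cohomotopy in degree four}

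For a spectrum $Y$, put $\bar H(Y)=H^4(Y;\bZ_2)/\text{torsion}$, and let $I(Y)\subseteq\bar H(Y)$ be the image of $[Y,\Sigma^4\ess_2]$. The spectrum $F(BJ_+,\ess_2)$ is connective for every compact Lie group $J$, by Proposition~\ref{prop-segal} and \eqref{eq-detect}.

\begin{lemma}\label{lem-X}
The group $\bar H(X)$ is free on the Thom class $u$, and $I(X)=16\bar H(X)$.
\end{lemma}

\begin{proof}
The group $Q$ acts with determinant $1$, so $S^\Theta$ is orientable and $H^4(X;\bZ_2)=\bZ_2u$. The transfer $X\to B\Theta^{S^\Theta}\simeq\Sigma^\infty S^4\sm B\TT^4_+$, followed by the projection to $S^4$, shows that $16u\in I(X)$.

For the converse, restrict the fibration with fiber $\Xi=\Xi_m$ from Lemma~\ref{lem-thom} to $BQ$, where it has a section. The map $S^\Theta\to\Sigma^\infty\Xi_+$ is a fiberwise fundamental class. Cap product with it is an equivalence $S^\Theta\sm F(\Xi_+,\ess_2)\simeq\Sigma^\infty\Xi_+$. Using the section twice, we get a map over $BQ$
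$$\ess_2\to\Sigma^\infty\Xi_+\simeq S^\Theta\sm F(\Xi_+,\ess_2)\to S^\Theta,$$
and hence a map $e\colon\Sigma^\infty BQ_+\to X$. The class $e^*u\in H^4(BQ;\bZ_2)\cong\bZ/16$ is the self-intersection class of the section.

Over the center $C_2$, the fiber $\Xi$ is the completion of a $4$-torus with the inversion action. There $e^*u$ restricts to the Euler class of four copies of the sign representation, which is nonzero. So $e^*u$ has order $16$. If $du\in I(X)$, then $d\,e^*u$ lies in the image of $\pi_{-4}F(BQ_+,\ess_2)=0$. Thus $16$ divides $d$.
\end{proof}

\begin{lemma}\label{lem-Y}
The spectra $Y_P=BW_G(P)^{\ad}$, for closed $2$-toral $P\le G$, represent finitely many homotopy types. If $y\in\bar H(Y_P)$ and $16y\in I(Y_P)$, then $8y\in I(Y_P)$.
\end{lemma}

\begin{proof}
If $P\not\le\TT^8$, then $P$ contains an element acting by inversion, and $W_G(P)$ is finite of order at most $2^8|Q|$. If $P\le\TT^8$, then $W_G(P)=(\TT^8/P)\rtimes Q_P$, where $Q_P$ is the stabilizer of $P$. The first claim follows from the Jordan--Zassenhaus theorem.

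Put $r=\dim W_G(P)$. If $r=0$ or $r>4$, then $\bar H(Y_P)=0$. Otherwise $\bar H(Y_P)$ injects into $\bar H(S^r\sm B\TT^r_+)$. If $0<r<4$, then $\pi_{r-4}F(B\TT^r_+,\ess_2)=0$, so $I(Y_P)=0$. The hypothesis then forces $y=0$. If $r=4$, then $Q_P\ne Q$, because the rational representation is simple. So $|Q_P|$ divides $8$, and the transfer to $S^4\sm B\TT^4_+$ shows that $8\bar H(Y_P)\subseteq I(Y_P)$.
\end{proof}

\subsection{The failure of the formula for closed subgroups}

\begin{proof}[Proof of Theorem~\ref{thm-counter}]
Suppose the two spectra were equivalent. There would be maps $(f_P)\colon X\to\prod Y_P$ and $g\colon\prod Y_P\to X$ with composite the identity. Let $b$ generate $H_4(X;\FF_2)$. Identify the $Y_P$ with finitely many model spectra, and partition the indices into finitely many blocks according to the model and the class $(f_P)_*b$. For a block $v$ with model $Y_v$, let $f_v\colon X\to Y_v$ be one of its maps $f_P$. Let $g_v\colon Y_v\to X$ be the diagonal inclusion on that block, followed by $g$.

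Mod $2$ homology commutes with products of connective spectra, so $\sum_v(g_vf_v)_*b=b$. For some $v$, therefore, $f_v^*g_v^*u$ is a unit multiple of $u$. By Lemma~\ref{lem-X}, $16g_v^*u\in I(Y_v)$. By Lemma~\ref{lem-Y}, $8g_v^*u\in I(Y_v)$. Applying $f_v^*$ gives $8u\in I(X)$, which contradicts Lemma~\ref{lem-X}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bauer} S. Bauer, \emph{On the Segal conjecture for compact Lie groups}, J. Reine Angew. Math. \textbf{400} (1989), 134--145.

\bibitem{br} H. S. Bergsaker and J. Rognes, \emph{The Segal conjecture for smash powers}, J. Topol. \textbf{16} (2023).

\bibitem{brumer} A. Brumer, \emph{Pseudocompact algebras, profinite groups and class formations}, J. Algebra \textbf{4} (1966), 442--470.

\bibitem{carlsson} G. Carlsson, \emph{Equivariant stable homotopy and Segal's Burnside ring conjecture}, Ann. of Math. \textbf{120} (1984), 189--224.

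\bibitem{cdd} G. Carlsson, C. L. Douglas, and B. I. Dundas, \emph{Higher topological cyclic homology and the Segal conjecture for tori}, Adv. Math. \textbf{226} (2011); arXiv:0803.2745.

\bibitem{cs} J. D. Christensen and N. P. Strickland, \emph{Phantom maps and homology theories}, Topology \textbf{37} (1998), 339--364.

\bibitem{cr} C. W. Curtis and I. Reiner, \emph{Methods of Representation Theory, Vol. I}, Wiley, 1981.

\bibitem{feshbach} M. Feshbach, \emph{The Segal conjecture for compact Lie groups}, Topology \textbf{26} (1987), 1--20.

\bibitem{gabriel} P. Gabriel, \emph{Des cat\'egories ab\'eliennes}, Bull. Soc. Math. France \textbf{90} (1962), 323--448.

\bibitem{lee} C.-N. Lee, \emph{Stable splittings of the dual spectrum of the classifying space of a compact Lie group}, Trans. Amer. Math. Soc. \textbf{331} (1992), 77--111.

\bibitem{lmm} L. G. Lewis, J. P. May, and J. E. McClure, \emph{Classifying $G$-spaces and the Segal conjecture}, in Current Trends in Algebraic Topology, Part 2, CMS Conf. Proc. \textbf{2}, 1982, 165--179.

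\bibitem{lms} L. G. Lewis, J. P. May, and M. Steinberger, \emph{Equivariant Stable Homotopy Theory}, Lecture Notes in Math. \textbf{1213}, Springer, 1986.

\bibitem{msz} J. P. May, V. P. Snaith, and P. Zelewski, \emph{A further generalization of the Segal conjecture}, Quart. J. Math. Oxford \textbf{40} (1989), 457--473.

\bibitem{minami} N. Minami, \emph{The relative Burnside module and the stable maps between classifying spaces of compact Lie groups}, Trans. Amer. Math. Soc. \textbf{347} (1995), 461--498.

\bibitem{nikolaus} T. Nikolaus, \emph{The generalized Segal conjecture and the coalgebraic Frobenius}, arXiv:2611.33372.

\bibitem{nishida} G. Nishida, \emph{On the $S^1$-Segal conjecture}, Publ. Res. Inst. Math. Sci. \textbf{19} (1983), 1153--1162.

\bibitem{ravenel} D. C. Ravenel, \emph{The Segal conjecture for cyclic groups and its consequences}, Amer. J. Math. \textbf{106} (1984), 415--446.

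\bibitem{roquette} P. Roquette, \emph{Realisierung von Darstellungen endlicher nilpotenter Gruppen}, Arch. Math. \textbf{9} (1958), 241--250.

\end{thebibliography}

\end{document}
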